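\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\hgt}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Cumulants of reduced residues and non-degenerate sums of fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We expand every moment, odd or even, of the number of reduced residues in a short interval in terms of the moments of orders two, three and five. The expansions are uniform in the modulus, and the exponents in their error terms are best possible up to $\epsilon$. For odd moments this refines an upper bound of Bloom and Kuperberg. For even moments of order $k$ it raises the saving in the exponent, due to Montgomery and Soundararajan, from $1/(7k)$ to $1$. We obtain the same expansions for averages of the refined singular series. The main ingredient is a bound for the number of solutions of $\sum_{i\leq k}a_i/q_i=0$ with no vanishing subsum.
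\end{abstract}
\maketitle

\section{Introduction}
Bloom and Kuperberg \cite{BK} bounded the odd moments of reduced residues in short intervals, and the odd averages of the refined singular series, to within a power of a logarithm. Here we refine both bounds to expansions with power-saving error terms. The same argument improves the error terms for even moments, a problem left open in \cite[Section 4.2]{BK}. Behind these results is an estimate for the number of ways in which fractions can add up to zero when no proper subsum does.

Throughout, $\epsilon>0$ is arbitrary and implied constants depend only on $k$ and $\epsilon$. For even $k$ we write $\mu_k=1\cdot 3\cdots(k-1)$, with $\mu_0=1$. Our bounds involve the non-decreasing sequence of exponents
\[\theta_1=\cdots=\theta_4=1,\quad \theta_5=\tfrac32,\quad \theta_6=\tfrac95,\quad \theta_7=2,\quad \theta_k=\tfrac k3\ \ (k\geq 8).\]

\subsection{Distribution of reduced residues}
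For integers $q,h\geq 1$ put $P=\phi(q)/q$ and $H=Ph$. Choose $t$ uniformly modulo $q$, and let $X$ count the $1\leq d\leq h$ with $\gcd(t+d,q)=1$. Its central moments are
\[m_k=\E(X-H)^k=\frac{M_k(q,h)}{q},\]
in the notation of \cite{MV,BK}. Montgomery and Vaughan \cite{MV} proved that $m_k\ll H+H^{k/2}$. For odd $k\geq 3$ and $h\geq 2$, the main theorem of \cite{BK} is that
\begin{equation}\label{eq-bk}
m_k\ll(\log h)^{O(1)}\bigl(H+H^{\frac{k-1}{2}}\bigr).
\end{equation}
For even $k$, Montgomery and Soundararajan \cite{MS} showed that $m_k$ equals $\mu_km_2^{k/2}$ up to an error $h^{k/2-1/(7k)}$ times a power of $P$.

Let $\kappa_k$ be the $k$th cumulant of $X$ (see Appendix~\ref{app}). Thus $\kappa_2=m_2$, $\kappa_3=m_3$, $\kappa_4=m_4-3m_2^2$ and $\kappa_5=m_5-10m_2m_3$. We show that the cumulants are much smaller than the moments.

\begin{theorem}\label{th-res}
Let $q,h\geq 1$. For every $k\geq 2$,
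\begin{equation}\label{eq-cum}
\kappa_k\ll H+H^{\theta_k+\epsilon}.
\end{equation}
If $k\geq 5$ is odd then
\begin{equation}\label{eq-odd}
m_k=\binom k3\mu_{k-3}m_3m_2^{\frac{k-3}{2}}+\binom k5\mu_{k-5}\kappa_5m_2^{\frac{k-5}{2}}+O\bigl(H+H^{\frac{k-3}{2}+\epsilon}\bigr),
\end{equation}
and if $k\geq 4$ is even then
\begin{equation}\label{eq-even}
m_k=\mu_km_2^{\frac k2}+O\bigl(H+H^{\frac{k-2}{2}+\epsilon}\bigr).
\end{equation}
The exponents $\frac{k-3}{2}$ in \eqref{eq-odd}, for $k\geq 7$, and $\frac{k-2}{2}$ in \eqref{eq-even} cannot be lowered.
\end{theorem}

Since $m_2\ll H$, it follows from \eqref{eq-cum} and \eqref{eq-odd} that for all odd $k\geq 3$
\begin{equation}\label{eq-odd2}
m_k=\binom k3\mu_{k-3}m_3m_2^{\frac{k-3}{2}}+O\bigl(H+H^{\frac k2-1+\epsilon}\bigr).
\end{equation}
So the whole of the term $H^{(k-1)/2}$ in \eqref{eq-bk} comes from the second and third moments, and what remains is smaller by $H^{1/2-\epsilon}$. In particular the case $k=3$ of \eqref{eq-bk} implies all the others, with a power of $\log h$ independent of $k$.

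Bloom and Kuperberg ask for the leading constant in an asymptotic formula for odd moments. It can be read off from \eqref{eq-odd2} whenever $m_2$ and $m_3$ are known. For example, La Bret\`eche's work \cite{dlB} leads to the following.

\begin{corollary}\label{cor}
Let $k\geq 3$ be odd, let $q$ be divisible by all primes up to $h$, and put $\beta=P\log h$. As $H\to\infty$,
\[M_k(q,h)\sim\binom k3\mu_{k-3}\Bigl(1-\frac{3\beta}{2}\Bigr)^2(1-\beta)^{\frac{k-3}{2}}qH^{\frac{k-1}{2}}.\]
\end{corollary}

\subsection{Distribution of prime $k$-tuples}
Let $\mathcal D=(d_1,\ldots,d_k)$ consist of distinct integers, occupying $\nu_p(\mathcal D)$ classes modulo $p$. The Hardy--Littlewood singular series and its refined form are
\[\mathfrak S(\mathcal D)=\prod_p\Bigl(1-\frac1p\Bigr)^{-k}\Bigl(1-\frac{\nu_p(\mathcal D)}{p}\Bigr),\qquad
\mathfrak S_0(\mathcal D)=\sum_{\mathcal E\subseteq\mathcal D}(-1)^{k-\abs{\mathcal E}}\mathfrak S(\mathcal E).\]
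Let $R_k=R_k(h)$ be the sum of $\mathfrak S_0(\mathcal D)$ over all such tuples with $1\leq d_i\leq h$. For even $k$ it is shown in \cite{MS} that
\begin{equation}\label{eq-ms}
R_k=\mu_k(-h\log h+Ah)^{k/2}+O\bigl(h^{\frac k2-\frac1{7k}+\epsilon}\bigr),
\end{equation}
where $A=2-\gamma-\log 2\pi$; for $k=2$ the error is $O(h^{1/2+\epsilon})$. For odd $k$ the bound $R_k\ll(\log h)^{O(1)}h^{(k-1)/2}$ is proved in \cite{BK}, following work of Kuperberg \cite{K} on $k=3$. La Bret\`eche \cite[Th\'eor\`eme 1.1]{dlB} proved\footnote{The constant is quoted as $9/2$ in \cite{BK}. We use the value in the current version of \cite{dlB}.} that $R_3\sim\frac94h(\log h)^2$, and predicted the first main term below.

\begin{theorem}\label{th-sing}
Let $h\geq 1$ and $K_5=R_5-10R_2R_3$. Then $K_5\ll h^{3/2+\epsilon}$, and for odd $k\geq 5$
\[R_k=\binom k3\mu_{k-3}R_3R_2^{\frac{k-3}{2}}+\binom k5\mu_{k-5}K_5R_2^{\frac{k-5}{2}}+O\bigl(h^{\frac{k-3}{2}+\epsilon}\bigr).\]
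For even $k\geq 4$ we have $R_k=\mu_kR_2^{k/2}+O(h^{k/2-1+\epsilon})$.
\end{theorem}

In particular, the error in \eqref{eq-ms} is $O(h^{(k-1)/2+\epsilon})$ for every even $k$.

\subsection{Adding fractions}
A solution of $x_1+\cdots+x_k=0$ is \emph{non-degenerate} if no non-empty proper subsum vanishes. Degenerate solutions account for the main terms above, and the error terms rest on a bound for the others. Its simplest form is as follows.

\begin{theorem}\label{th-simple}
Let $k\geq 2$ and $1\leq n\leq Q$. The equation
\[\frac{a_1}{q_1}+\cdots+\frac{a_k}{q_k}=0\]
has $\ll Q^{\epsilon}n^k(Q/n)^{\theta_k}$ non-degenerate solutions in reduced fractions with $\abs{a_i}\leq n$ and $1\leq q_i\leq Q$.
\end{theorem}

The closest earlier results are these.
\begin{itemize}
\item Counting all solutions, the exponent of $Q/n$ is $k/2$ for even $k$, essentially by \cite{MV}, and $(k-1)/2$ for odd $k$, by \cite[Theorem 3]{BK}. Degenerate solutions make these exponents sharp. Ours is smaller for every $k\geq 4$.
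\item For non-degenerate solutions, \cite[Conjecture 1]{BK} (stated for odd $k$) predicts the exponent $1$.
\item Heath-Brown \cite{HB} obtained the exponent $1$ for $k=4$ and $n=1$. We use his theorem.
\item For $n=1$ and equally many signs of each kind, Konyagin and Korolev \cite{KK1,KK2} gave asymptotic formulae with power-saving error terms for the total number of solutions.
\end{itemize}
We reach the conjectured exponent only for $k\leq 4$. Section~\ref{sec-frac} proves a more flexible form of Theorem~\ref{th-simple}, Section~\ref{sec-mom} contains the applications, and Section~\ref{sec-rem} discusses what remains.

\section{Adding fractions without vanishing subsums}\label{sec-frac}

Fix a real number $h\geq 1$. For $x=a/q$ in lowest terms, with $q\geq1$, define
\[\hgt x=\max(\abs a,q/h)=q\max(\abs x,1/h).\]
Note that $\hgt x\geq 1$ if $x\neq 0$. In Section~\ref{sec-mom} the frequency $x$ will carry the weight $1/\hgt x$.

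\begin{theorem}\label{th-gen}
Let $k\geq 2$, let $h,n_1,\ldots,n_k\geq 1$, and put $N=n_1\cdots n_k$. The number of non-degenerate solutions of $x_1+\cdots+x_k=0$ in rationals with $\hgt{x_i}\leq n_i$ is
\[\ll(hN)^{\epsilon}h^{\theta_k}N.\]
\end{theorem}

Theorem~\ref{th-simple} is the case $h=Q/n$, $n_i=n$. In this section we write $x_i=a_i/q_i$ in lowest terms, $[k]=\{1,\ldots,k\}$, $x_S=\sum_{i\in S}x_i$ and $u^+=\max(u,0)$. The notation $A\lessapprox B$ means that $A\ll(hN)^\epsilon B$ for all $\epsilon>0$.

\subsection{The cases $k=2$ and $k=4$}
If $k=2$ then $x_2=-x_1$, and there are at most $2h\min(n_1,n_2)^2\leq 2hN$ solutions.

For $k=4$ we move the numerators into the denominators. Let $U_k(Q)$ count the non-degenerate solutions of $\sum_{i\leq k}1/y_i=0$ in non-zero integers with $\abs{y_i}\leq Q$.

\begin{lemma}\label{lem-unit}
The number of solutions in Theorem~\ref{th-gen} is $\lessapprox U_k(hN)$.
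\end{lemma}
\begin{proof}
Put $y_i=a_1\cdots a_k/x_i=q_i\prod_{j\neq i}a_j$. Then $\abs{y_i}\leq hN$, and $\sum 1/y_i=0$ is non-degenerate. Each $a_j$ divides some $y_i$, so by the divisor bound $y$ leaves $\lessapprox1$ choices for the numerators. These and $y$ determine $x$.
\end{proof}

Heath-Brown \cite{HB} proved that Cayley's cubic surface $\sum_{i\leq 4}1/y_i=0$ has $O(B(\log B)^6)$ primitive integer points of size at most $B$, for $B\geq2$, off its nine lines. Non-degenerate solutions avoid these lines. Summing over common factors gives $U_4(Q)\ll Q(\log 2Q)^7$, and the case $k=4$ follows.

\subsection{A special case when $k=5$}
The following example shows the idea; it is not used later. Suppose that $x_i=\pm1/q_i$ and $q_i=\prod_{j\neq i}g_{ij}$, where the ten integers $g_{ij}=g_{ji}\asymp G$ are pairwise coprime. Here $h\asymp G^4$ and $N=1$.

The denominator of $x_1+x_2=-(x_3+x_4+x_5)$ divides the product of the six $g_{ij}$ with $i\leq2<j$, so $\hgt{x_1+x_2}\ll G^2$. By the case $k=4$ there are $\lessapprox G^6$ choices for $(x_1+x_2,x_3,x_4,x_5)$. The divisor bound then fixes those six $g_{ij}$. Two possible values of $x_1$ now differ by a multiple of $1/(g_{12}g_{12}')$ and are both $O(G^{-4})$, so there are $O(1)$ of them. In total there are $\lessapprox h^{3/2}$ solutions.

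In general we either merge a few well-chosen fractions in this way, or reveal all the fractions one by one in a random order.

\subsection{Proof of Theorem~\ref{th-gen}}
We use induction on $k$. There are four steps.
\begin{itemize}
\item \textbf{Step one} records the common factors of the denominators as a weighted hypergraph.
\item \textbf{Step two} bounds the number of solutions in terms of its cuts.
\item \textbf{Step three} treats $k=3,5,6,7$ by merging.
\item \textbf{Step four} treats $k\geq 8$.
\end{itemize}

\subsubsection{Step one}
As in \cite{BK}, we use relative greatest common divisors. For non-empty $I\subseteq[k]$, let $g_I$ be the product of $p$ over all prime powers $p^j>1$ for which $\{i:p^j\mid q_i\}=I$. Put $L_S=\operatorname{lcm}(q_i:i\in S)$, with $L_\emptyset=1$. Comparing prime powers gives, for any $r\geq 1$ sets,
\begin{equation}\label{eq-gcd}
\gcd(L_{S_1},\ldots,L_{S_r})=\prod_{I\text{ meets every }S_j}g_I.
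\end{equation}
Since $x_S=-x_{[k]\setminus S}$, the denominator of $x_S$ divides $\gcd(L_S,L_{[k]\setminus S})$. Taking $S=\{i\}$ shows that $g_{\{i\}}=1$. From now on $I$ always has at least two elements.

Divide the solutions into $\lessapprox 1$ classes, in each of which every $g_I$ and every $\max(\abs{x_i},1/h)$ varies by at most a factor of $2$. It suffices to bound the size of one class $\mathcal C$. Using a fixed member of $\mathcal C$, define
\[\gamma_I=\log g_I,\qquad \eta_i=-\log\max(\abs{x_i},1/h),\qquad \eta=\log h.\]
After relabelling, $\eta\geq\eta_1\geq\cdots\geq\eta_k$. Say that $S$ \emph{cuts} $I$ if $I$ meets both $S$ and its complement, and put
\[d(S)=\sum_{I\text{ cut by }S}\gamma_I,\qquad W(S)=\sum_{i\in S}d(i)-d(S),\qquad \eta_S=\min_{i\in S}\eta_i.\]
Here $d(i)=d(\{i\})=\log q_i$, so that
\[\alpha_i:=d(i)-\eta_i=\log\hgt{x_i}\in[0,\log n_i].\]
By \eqref{eq-gcd}, all members of $\mathcal C$ satisfy $\hgt{x_S}\ll\exp(d(S)-\eta_S)$ for $\emptyset\neq S\subsetneq[k]$. The increase in size caused by merging $S$ is measured by
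\[\Delta(S)=d(S)-\eta_S-\sum_{i\in S}\alpha_i=\sum_{i\in S}\eta_i-\eta_S-W(S),\]
which vanishes on singletons.

Finally, for $v\notin T$ let $\rho(v,T)=W(T\cup\{v\})-W(T)$. A set $I$ contributes to $\rho(v,T)$ only if it contains $v$ and meets $T$. It then contributes $2\gamma_I$ if $I\subseteq T\cup\{v\}$, and $\gamma_I$ otherwise. For non-empty $T$ we have
\begin{equation}\label{eq-step}
\Delta(T\cup\{v\})-\Delta(T)=\max(\eta_v,\eta_T)-\rho(v,T).
\end{equation}

\subsubsection{Step two}
The next lemma adapts the spacing argument from the proof of \cite[Theorem 4]{BK}.

\begin{lemma}\label{lem-one}
Let $[k]=T\sqcup\{v\}\sqcup U$. Among the members of $\mathcal C$ with prescribed $x_i$ for $i\in U$, the number of values of $x_v$ is
\[\lessapprox\exp\bigl((\rho(v,T)-\eta_v)^+\bigr).\]
If $T\neq\emptyset$ then $\eta_v$ may be replaced by $\max(\eta_v,\eta_T)$.
\end{lemma}
\begin{proof}
The integers $b=\gcd(L_T,L_U)$ and $c=\gcd(q_v,L_U)$ divide the known integer $L_U$, so there are $\lessapprox1$ choices for them. Fix one. Let $g$ be the product of the $g_I$ with $v\in I$ and $I\cap U=\emptyset$; all these $I$ meet $T$. By \eqref{eq-gcd}, $q_v=cg$ and the denominator of $x_T$ divides $bg$.

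If $x$ and $x'$ are two of the solutions in question, then
\[x_v-x_v'=x_T'-x_T\in\frac{1}{cgg'}\bbz\cap\frac{1}{bgg'}\bbz=\frac{1}{\gcd(b,c)gg'}\bbz.\]
Now $\gcd(b,c)$ is the product of the $g_I$ for which $I$ meets each of $T$, $\{v\}$ and $U$. Hence $\gcd(b,c)gg'\ll\exp\rho(v,T)$, and distinct values of $x_v$ are $\gg\exp(-\rho(v,T))$ apart. They lie in an interval of length $O(\exp(-\eta_v))$. If $T\neq\emptyset$ they also lie within $O(\exp(-\eta_T))$ of the known number $-x_U$.
\end{proof}

\begin{lemma}\label{lem-two}
Let $v_1,\ldots,v_k$ be an ordering of $[k]$. Put $S_j=\{v_1,\ldots,v_j\}$ and $\Delta_j=\Delta(S_j)$. Then
\begin{equation}\label{eq-order}
\abs{\mathcal C}\lessapprox N\exp\Bigl(\sum_{j=1}^k\bigl(\eta_{v_j}-\rho(v_j,S_{j-1})\bigr)^+\Bigr),
\end{equation}
and, for $2\leq m<k$,
\begin{equation}\label{eq-merge}
\abs{\mathcal C}\lessapprox Nh^{\theta_{k-m+1}}\exp\Bigl(\sum_{j=2}^m(\Delta_j-\Delta_{j-1})^+\Bigr).
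\end{equation}
\end{lemma}
\begin{proof}
Write $\rho_j=\rho(v_j,S_{j-1})$. Choose $x_{v_k},\ldots,x_{v_1}$ in turn, using Lemma~\ref{lem-one} with $T=S_{j-1}$. Since $\sum_j\rho_j=W([k])=\sum_i d(i)$, we have
\[\sum_j(\rho_j-\eta_{v_j})^+=\sum_i\alpha_i+\sum_j(\eta_{v_j}-\rho_j)^+,\]
which gives \eqref{eq-order}.

For \eqref{eq-merge}, note that $x_{S_m}$ and the $x_i$ with $i\notin S_m$ form a non-degenerate solution in $k-m+1$ variables. By induction there are
\[\lessapprox h^{\theta_{k-m+1}}\exp(d(S_m)-\eta_{S_m})\prod_{i\notin S_m}n_i\leq Nh^{\theta_{k-m+1}}\exp(\Delta_m)\]
choices for it. Next choose $x_{v_m},\ldots,x_{v_2}$ in turn, which determines $x_{v_1}$. By Lemma~\ref{lem-one} and \eqref{eq-step} there are $\lessapprox\exp((\Delta_{j-1}-\Delta_j)^+)$ choices for $x_{v_j}$. As $\Delta_1=0$,
\[\Delta_m+\sum_{j=2}^m(\Delta_{j-1}-\Delta_j)^+=\sum_{j=2}^m(\Delta_j-\Delta_{j-1})^+.\qedhere\]
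\end{proof}

\subsubsection{Step three}
Each $I\ni1$ contributes at least $2\gamma_I$ to $\sum_{u\neq1}\rho(1,\{u\})$, so this sum is at least $2d(1)\geq2\eta_1$. By \eqref{eq-step}, some $u$ has
\[\Delta(\{1,u\})\leq\Bigl(1-\frac{2}{k-1}\Bigr)\eta.\]
Now \eqref{eq-merge} with $m=2$ proves the theorem for $k=3$ and $k=5$, since $\theta_3=\theta_2$ and $\theta_5=\theta_4+\frac12$.

For $k=6$ and $k=7$ we need two more lemmas.

\begin{lemma}\label{lem-set}
If $k=6$ there is a set $S$ with $\abs S=3$ and $\Delta(S)\leq\frac45\eta$. If $k=7$ there is a set $S$ with $\abs S=4$ and $\Delta(S)\leq\eta$.
\end{lemma}
\begin{proof}
If $k=6$ let $b_1=\cdots=b_6=\frac3{10}$. If $k=7$ let $b_1=\cdots=b_5=\frac4{15}$ and $b_6=b_7=\frac13$. Choose a random set $S$ of size $k-3$ as follows. For each $i\in\{k-1,k\}$, with probability $b_i$ it consists of $i$ and a uniformly random $(k-4)$-subset of $[k-2]$. Otherwise it is a uniformly random $(k-3)$-subset of $[k-2]$.

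The probability that $S$ cuts a pair $\{i,j\}$ is $b_i+b_j$. Indeed, according as two, one or none of $i,j$ lie in $[k-2]$, it is
\begin{align*}
k=6:&\qquad \tfrac35\cdot\tfrac23+\tfrac25\cdot\tfrac12=\tfrac35,\qquad \tfrac35\cdot\tfrac12+\tfrac25\cdot\tfrac34=\tfrac35,\qquad \tfrac35;\\
k=7:&\qquad \tfrac23\cdot\tfrac35+\tfrac13\cdot\tfrac25=\tfrac8{15},\qquad \tfrac13\bigl(\tfrac25+\tfrac35+\tfrac45\bigr)=\tfrac35,\qquad \tfrac23.
\end{align*}
A cut triple contains exactly two cut pairs, and any four of the $b_i$ sum to more than $1$. So every $I$ is cut with probability at most $\sum_{i\in I}b_i$, and $\E\, d(S)\leq\sum_ib_i(\eta_i+\alpha_i)$. Each $i$ lies in $S$ with probability at least $b_i$, and $\alpha_i\geq0$. Therefore
\[\E\,\Delta(S)\leq\sum_ib_i\eta_i-\E\,\eta_{\max S}.\]
We have $\max S=i$ with probability $b_i$ for each $i\geq k-2$, and $\max S=k-3$ otherwise. The right-hand side is thus $\frac3{10}(\eta_1+\eta_2)+\frac15\eta_3\leq\frac45\eta$ if $k=6$, and $\frac4{15}(\eta_1+\eta_2+\eta_3)+\frac15\eta_4\leq\eta$ if $k=7$.
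\end{proof}

\begin{lemma}\label{lem-sub}
If $\abs S=m\in\{3,4\}$, then some $T\subset S$ with $\abs T=m-1$ satisfies $\Delta(T)\leq\frac{m-2}{m}(\Delta(S)+\eta)$.
\end{lemma}
\begin{proof}
All sums over $T$ run over the $m$ subsets of $S$ of size $m-1$. We claim that $\sum_TW(T)\geq(m-2)W(S)$. Let $r=\abs{I\cap S}$. The coefficient $c$ of $\gamma_I$ in $W(S)$ is $0$ if $r\leq1$, and $r-1+1_{I\subseteq S}\leq r$ otherwise. Its coefficient in $\sum_TW(T)$ is $0$ if $r\leq 1$, is $(m-2)c$ if $r=2$, is $m(m-2)$ if $r=m$, and is $c+3$ if $(r,m)=(3,4)$. This proves the claim.

Next, the expression
\[\sum_T\Bigl(\sum_{i\in T}\eta_i-\eta_T\Bigr)-(m-2)\Bigl(\sum_{i\in S}\eta_i-\eta_S\Bigr)\]
is the sum of the $m-2$ largest $\eta_i$ with $i\in S$, so is at most $(m-2)\eta$. Hence $\sum_T\Delta(T)\leq(m-2)(\Delta(S)+\eta)$.
\end{proof}

If $k=6$, these lemmas give an ordering with $\Delta_3\leq\frac45\eta$ and $\Delta_2\leq\frac35\eta$. If $\Delta_2\leq0$ we use \eqref{eq-merge} with $m=2$, and obtain the exponent $\theta_5<\frac95$. Otherwise we take $m=3$. The sum in \eqref{eq-merge} is then $\max(\Delta_2,\Delta_3)\leq\frac45\eta$, and the exponent is $\theta_4+\frac45=\frac95$.

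If $k=7$, they give an ordering with $\Delta_4\leq\eta$, $\Delta_3\leq\eta$ and $3\Delta_2\leq\Delta_3+\eta$. There are three cases.
\begin{itemize}
\item If $\Delta_2\leq0$, take $m=2$. The exponent is $\theta_6<2$.
\item If $\Delta_2>\max(0,\Delta_3)$, then $\Delta_2\leq\eta/2$. Take $m=3$. The sum in \eqref{eq-merge} is $\Delta_2$, and the exponent is $\theta_5+\frac12=2$.
\item If $0<\Delta_2\leq\Delta_3$, take $m=4$. The sum is $\max(\Delta_3,\Delta_4)\leq\eta$, and the exponent is $\theta_4+1=2$.
\end{itemize}

\subsubsection{Step four}
Let $k\geq8$. For $u\neq v$ put
\[w_{uv}=\gamma_{\{u,v\}}+\frac12\sum_{\abs I=3,\ u,v\in I}\gamma_I,\]
so that $\rho(v,\{u\})\geq2w_{uv}$. If some $w_{uv}\geq\eta/3$ then $\Delta(\{u,v\})\leq\eta/3$, and \eqref{eq-merge} with $m=2$ gives the exponent $\theta_{k-1}+\frac13\leq\frac k3$. So assume that all $w_{uv}<\eta/3$.

Order $[k]$ uniformly at random. Fix $v$, let $T$ be the set of its predecessors, and put $Z=d(v)-\rho(v,T)$. A set $I\ni v$ contributes $\gamma_I$ to $Z$ if $v$ comes first in $I$, contributes $-\gamma_I$ if $v$ comes last in $I$, and contributes nothing otherwise. Let $\sigma_u=-1$ for $u\in T$ and $\sigma_u=1$ for the other $u\neq v$. Then
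\[Z=\sum_{u\neq v}w_{uv}\sigma_u+Z',\]
where $Z'$ is the contribution of the sets with $\abs I\geq4$. In such a set $v$ comes first with probability at most $\frac14$, so
\[\E(Z')^+\leq\frac14\sum_{I\ni v,\ \abs I\geq4}\gamma_I=\frac14\Bigl(d(v)-\sum_{u\neq v}w_{uv}\Bigr).\]
If $A\subseteq[k]\setminus\{v\}$ has $r$ elements, then $\abs{A\cap T}$ is uniform on $\{0,\ldots,r\}$. Hence
\[\E\Bigl(\sum_{u\in A}\sigma_u\Bigr)^+=\frac1{r+1}\sum_{j=0}^r(r-2j)^+\leq\frac{r+1}{4}.\]
Apply this to $A=\{u:w_{uv}>s\}$ and integrate over $0\leq s\leq\eta/3$. Since $u\mapsto u^+$ is subadditive and homogeneous,
\[\E\Bigl(\sum_{u\neq v}w_{uv}\sigma_u\Bigr)^+\leq\frac14\Bigl(\sum_{u\neq v}w_{uv}+\frac\eta3\Bigr).\]
Therefore $\E Z^+\leq\frac14(d(v)+\eta/3)$.

If $\eta_v\leq0$ then $(\eta_v-\rho(v,T))^+=0$. Otherwise $\lambda=\eta_v/d(v)$ lies in $(0,1]$ and $\eta_v-\rho(v,T)\leq\lambda Z$, so
\[\E\bigl(\eta_v-\rho(v,T)\bigr)^+\leq\frac14\Bigl(\eta_v+\frac\eta3\Bigr)\leq\frac\eta3.\]
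Summing over $v$, we find an ordering for which the sum in \eqref{eq-order} is at most $k\eta/3$. This completes the proof of Theorem~\ref{th-gen}. \qed

\section{Odd and even moments}\label{sec-mom}

We may assume that $q$ is squarefree, since $P$ and the law of $X$ depend only on the primes dividing $q$. Write $e(u)=e^{2\pi iu}$, and recall that $t$ is uniform modulo $q$. We use the Fourier expansion of \cite{MV,MS}, but apply it to cumulants instead of moments.

\subsection{Connected tuples}
Let $s\geq2$. Call a tuple $x_1,\ldots,x_s\in(-\frac12,\frac12]\cap q^{-1}\bbz$ \emph{connected} if the joint cumulant $\kappa(e(tx_1),\ldots,e(tx_s))$ is non-zero. Connected tuples can have vanishing subsums, as $(x,x,-x,-x)$ shows. They can nevertheless be counted by Theorem~\ref{th-gen}.

\begin{lemma}\label{lem-conn}
Connected tuples have non-zero entries. For $n_1,\ldots,n_s\geq1$ with product $N$, the number of connected tuples with $\hgt{x_i}\leq n_i$ is $\ll_{s,\epsilon}(hN)^\epsilon h^{\theta_s}N$.
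\end{lemma}
\begin{proof}
We have $\E\prod_{i\in B}e(tx_i)=1_{x_B\in\bbz}$. A \emph{block} is a minimal non-empty $B\subseteq[s]$ with $x_B\in\bbz$. Every $B$ with $x_B\in\bbz$ is a disjoint union of blocks. So if $T$ cuts no block, then $x_B\in\bbz$ holds precisely when both $x_{B\cap T}$ and $x_{B\setminus T}$ are integers. By the vanishing criterion in Appendix~\ref{app}, it follows that for a connected tuple every $\emptyset\neq T\subsetneq[s]$ cuts a block. In particular each $i$ lies in a block larger than $\{i\}$, and so $x_i\neq0$.

For each block $B$, form $x^B\in\bbq^s$ by replacing the entries of $x$ outside $B$ with $0$, and then subtracting the integer $x_B$ from an entry of largest modulus. If $x_B\neq0$, that entry has modulus at least $1/s$. Thus $x^B$ has sum zero and $\abs{x_i^B}\ll\abs{x_i}$. Put
\[y=\sum_Bc_Bx^B,\qquad c_B\in\{1,\ldots,2^s\}.\]
For $\emptyset\neq T\subsetneq[s]$, the subsum $y_T$ is a linear form in the $c_B$. It is not the zero form, because if $T$ cuts $B$ then the coefficient of $c_B$ is congruent to $x_{B\cap T}\notin\bbz$ modulo $1$. So it vanishes for at most a proportion $2^{-s}$ of the choices. There are fewer than $2^s$ sets $T$, and hence some choice makes $y$ a non-degenerate solution of $\sum y_i=0$.

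Finally, $y_i=u_ix_i+v_i$ with bounded integers $u_i\geq1$ and $v_i$, and $\abs{y_i}\ll\abs{x_i}$. Hence $\hgt{y_i}\ll\hgt{x_i}$, and each $y$ arises from $O(1)$ tuples $x$. Now apply Theorem~\ref{th-gen}.
\end{proof}

\subsection{Cumulants of singular series sums}
Define $\mathfrak S(\mathcal D;q)$ and $\mathfrak S_0(\mathcal D;q)$ by restricting the Euler products to $p\mid q$. Let $S_j$ and $S_j^0$ be their respective sums over all $j$-tuples of distinct integers in $[1,h]$, with $S_0=S_0^0=1$.

\begin{lemma}\label{lem-fact}
For $1\leq j\leq k$, the $j$th cumulant of each of the sequences $(S_i)$ and $(S_i^0)$ is $O(h^{\theta_j+\epsilon})$, uniformly in $q$.
\end{lemma}
\begin{proof}
For primes $p\mid q$ and for $r\mid q$ put
\[\xi_p(t)=\frac{1-p1_{p\mid t}}{p-1}=-\frac1{p-1}\sum_{a=1}^{p-1}e(at/p),\qquad \xi_r=\prod_{p\mid r}\xi_p.\]
Then $\sum_{r\mid q}\xi_r(t)=P^{-1}1_{\gcd(t,q)=1}$, so
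\begin{equation}\label{eq-exp}
\mathfrak S(\mathcal D;q)=\sum_{r_1,\ldots,r_j\mid q}\E\prod_{i=1}^j\xi_{r_i}(t+d_i).
\end{equation}
The same formula holds for $\mathfrak S_0(\mathcal D;q)$ with all $r_i>1$. Let $R=h^{4k}$ and $f=\sum_{r\mid q,\,r\leq R}\xi_r$, omitting $r=1$ when treating $(S_i^0)$. The argument is the same in both cases.

\emph{Truncation.} A term of \eqref{eq-exp} equals $\prod_{p\mid q}A_p(\{i:p\mid r_i\})$, where $A_p(I)=\E\prod_{i\in I}\xi_p(t+d_i)$. We have $A_p(\emptyset)=1$, and $A_p(I)=0$ if $\abs I=1$. If $\abs I\geq2$ then $A_p(I)\ll p^{-1}$, and $A_p(I)\ll p^{-2}$ unless $p$ divides the non-zero integer $D=\prod_{i<l}(d_i-d_l)$. Therefore
\[\prod_{p\mid q}\Bigl(1+p^{1/2}\sum_{I\neq\emptyset}\abs{A_p(I)}\Bigr)\ll\prod_{p\mid D}\bigl(1+O(p^{-1/2})\bigr)\ll h^\epsilon.\]
So \eqref{eq-exp} is $O(h^\epsilon)$, and by Rankin's trick the terms with some $r_i>R$ contribute $O(R^{-1/2}h^\epsilon)$. Thus the $j$th term of our sequence is $O(h^{j+\epsilon})$, and it differs by $O(h^{j-2k+\epsilon})$ from
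\[\widetilde S_j=\sum_{\substack{1\leq d_1,\ldots,d_j\leq h\\ \text{distinct}}}\E\prod_{i=1}^jf(t+d_i).\]
Replacing our sequence by $(\widetilde S_j)$ therefore changes each of its first $k$ cumulants by $O(1)$.

\emph{Removing distinctness.} Put $Y_\ell=\sum_{d\leq h}f(t+d)^\ell$. As formal power series,
\[\sum_j\widetilde S_j\frac{z^j}{j!}=\E\prod_{d\leq h}\bigl(1+zf(t+d)\bigr)=\E\exp\Bigl(\sum_{\ell\geq1}\frac{(-1)^{\ell-1}z^\ell}{\ell}Y_\ell\Bigr).\]
Taking logarithms, the $j$th cumulant of $(\widetilde S_i)$ is a linear combination, with bounded coefficients, of joint cumulants $\kappa(Y_{\ell_1},\ldots,Y_{\ell_s})$ with $\ell_1+\cdots+\ell_s=j$. It suffices to bound each of these by $O(h^{\theta_s+\epsilon})$.

\emph{Fourier expansion.} For $\ell\leq k$ write $f(t)^\ell=\sum_xF_\ell(x)e(tx)$, where $x\in(-\frac12,\frac12]\cap q^{-1}\bbz$ has denominator $r\leq R^k$. The Fourier coefficients of $f$ are dominated in modulus by the non-negative ones of $\prod_{p\mid q,\,p\leq R}(1-\xi_p)$, and the same follows for $\ell$th powers. Now
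\[(1-\xi_p(t))^\ell=\lambda+(2^\ell-\lambda)1_{p\mid t},\qquad \lambda=\Bigl(\frac{p-2}{p-1}\Bigr)^\ell\in[0,1],\]
has Fourier coefficient at most $1+2^\ell/p$ at zero, and at most $2^\ell/p$ elsewhere. Hence
\[\abs{F_\ell(x)}\leq\frac{2^{\ell\omega(r)}}{r}\prod_{p\leq R}\Bigl(1+\frac{2^\ell}{p}\Bigr)\ll\frac{h^\epsilon}{r}.\]
Since $\abs{\sum_{d\leq h}e(dx)}\leq\min(h,1/\abs x)$, the coefficient of $e(tx)$ in $Y_\ell$ is $O(h^\epsilon/\hgt x)$.

Taking $x=0$ gives $\kappa(Y_\ell)=\E Y_\ell\ll h^{1+\epsilon}$. For $s\geq2$, multilinearity gives
\[\kappa(Y_{\ell_1},\ldots,Y_{\ell_s})\ll h^\epsilon\sum_{\substack{x\text{ connected}\\ \hgt{x_i}\leq R^k}}\frac{1}{\hgt{x_1}\cdots\hgt{x_s}}.\]
Split each $\hgt{x_i}\geq1$ into dyadic ranges. By Lemma~\ref{lem-conn} the sum is $O(h^{\theta_s+\epsilon})$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{th-res}}
Let $c_j$ be the cumulants of $(S_j)$, so that $c_1=h$. We have $\E(1+z)^X=\sum_jP^jS_jz^j/j!$. Taking logarithms and putting $z=e^u-1$ gives
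\begin{equation}\label{eq-stir}
\kappa_k=\sum_{j=1}^k\genfrac\{\}{0pt}{}{k}{j}P^jc_j,
\end{equation}
with Stirling numbers of the second kind as coefficients. We may take $\epsilon\leq1$. For $j\geq2$ we then have $\theta_j+\epsilon\leq j$, so Lemma~\ref{lem-fact} gives
\[P^jc_j\ll P^jh^{\theta_j+\epsilon}\leq H^{\theta_j+\epsilon}.\]
This proves \eqref{eq-cum}.

Next,
\begin{equation}\label{eq-part}
m_k=\sum_\pi\prod_{B\in\pi}\kappa_{\abs B},
\end{equation}
where $\pi$ runs over the partitions of $[k]$ with no part of size one. The main term of \eqref{eq-even} comes from the partitions into pairs. The main terms of \eqref{eq-odd} come from those with one part of size $3$ or $5$ and all other parts pairs. If $H\leq1$, every term of \eqref{eq-part} is $O(H)$ and we are done.

Suppose that $H>1$, and put $\delta_j=j/2-\theta_j$. By \eqref{eq-cum}, a partition contributes $O(H^{k/2-\delta+\epsilon})$, where $\delta=\sum_{B\in\pi}\delta_{\abs B}$. We have
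\[\delta_2=0,\qquad\delta_3=\tfrac12,\qquad\delta_j\geq1\ \ (j\geq4),\qquad\delta_j\geq\tfrac32\ \ (j\geq7\text{ odd}).\]
If $k$ is even, every remaining partition has a part of size at least $4$ or two parts of size $3$, so $\delta\geq1$. If $k$ is odd, every remaining partition has three odd parts, or an odd part of size at least $7$, or both an odd part and an even part of size at least $4$. In each case $\delta\geq\frac32$. This proves \eqref{eq-odd} and \eqref{eq-even}.

It remains to show that these exponents are sharp. Fix a large $h$. Since $\sum1/p$ diverges, there is a sequence of moduli $q$ whose least prime factor tends to infinity and along which $P\to h^{-1/2}$. Along it $\mathfrak S(\mathcal D;q)\to1$, so $\sum_jS_jz^j/j!\to(1+z)^h$ and $c_j\to(-1)^{j-1}(j-1)!\,h$. By \eqref{eq-stir} we can therefore choose $q$ with $H\asymp h^{1/2}$ and $\kappa_j\asymp H$, all positive, for $2\leq j\leq k$.

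Every term of \eqref{eq-part} is then positive. Among those omitted from the main terms is one with parts $4,2,\ldots,2$ if $k$ is even, and one with parts $4,3,2,\ldots,2$ if $k\geq7$ is odd. These have sizes $\asymp H^{(k-2)/2}$ and $\asymp H^{(k-3)/2}$ respectively. \qed

\subsection{Proof of Theorem~\ref{th-sing}}
Fix $h$, take $q=\prod_{p\leq y}p$, and let $y\to\infty$. Then $S_j^0\to R_j$. Since Lemma~\ref{lem-fact} is uniform in $q$, the cumulants $K_j$ of the sequence $(R_j)$ satisfy $K_j\ll h^{\theta_j+\epsilon}$. As $R_1=0$, we have $K_1=0$, $K_2=R_2$, $K_3=R_3$ and $K_5=R_5-10R_2R_3$. Thus \eqref{eq-part} holds with $R_k$ and $K_j$ in place of $m_k$ and $\kappa_j$, and the same discussion of partitions completes the proof. \qed

\subsection{An explicit formula}
We now prove Corollary~\ref{cor}. Let $S_j^*$ be the analogue of $S_j$ for the full singular series, so that
\[S_2^*=h(h-1)+R_2,\qquad S_3^*=h(h-1)(h-2)+3(h-2)R_2+R_3.\]
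Every prime $p\nmid q$ exceeds $h$, and so has $\nu_p(\mathcal D)=j$ for all the $j$-tuples considered. Hence, for $j=2,3$,
\[S_j=S_j^*\Bigl(1+\binom j2\tau+O(h^{-2})\Bigr),\qquad\tau=\sum_{p\nmid q}p^{-2}\leq\frac1h.\]
We use $R_2\sim-h\log h$ from \eqref{eq-ms} and $R_3\sim\frac94h(\log h)^2$ from \cite{dlB}. In particular $S_3^*-hS_2^*\ll h^2\log h$, and so
\[c_2=S_2-h^2=R_2+O(h),\qquad c_3=S_3-3hS_2+2h^3=R_3+O(h\log h).\]
By Mertens' theorem $\beta\leq e^{-\gamma}+o(1)$, and $e^{-\gamma}<\frac23$. Now \eqref{eq-stir} gives $m_2\sim(1-\beta)H$ and
\[m_3=H+3P^2c_2+P^3c_3\sim\bigl(1-\tfrac32\beta\bigr)^2H.\]
For $k\geq5$ insert these in \eqref{eq-odd2}. \qed

\section{Further remarks}\label{sec-rem}

\subsection{Improving Theorem~\ref{th-res}}
We expect that $\kappa_k\ll H+H^{1+\epsilon}$ for every $k$, but have proved this only for $k\leq4$. Our argument reduces the question to unit fractions. If $U_j(Q)\ll Q^{1+\epsilon}$ for all $2\leq j\leq k$, then Lemma~\ref{lem-unit} gives Theorem~\ref{th-gen} with exponent $1$ for these $j$, and Section~\ref{sec-mom} gives the expected bound for $\kappa_k$. The same lemma shows that \cite[Conjecture 1]{BK}, with $Q^\epsilon$ in place of a power of $\log Q$, is equivalent to its case $n=1$.

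The first case that we cannot reach is $U_5(Q)\ll Q^{1+\epsilon}$. It would allow the term containing $\kappa_5$ in \eqref{eq-odd} to be absorbed into the error.

\subsection{Improving Theorem~\ref{th-simple}}
The constant $\frac13$ in $\theta_k=k/3$ can probably be lowered, but any exponent $\theta_k=o(k)$ would have a strong consequence. Let $r(m)$ count the solutions of $4/m=1/x+1/y+1/z$ in positive integers; all of them have $x,y,z\leq2m^4$. Adding any $\ell$ solutions and subtracting $4\ell/m$ gives a non-degenerate relation with $k=3\ell+1$ terms and bounded numerators. Hence $r(m)^\ell\ll m^{4\theta_k+\epsilon}$, and $\theta_k=o(k)$ would give $r(m)\ll m^\epsilon$. For comparison, the exponent obtained by Elsholtz and Planitzer \cite{EP} is $\frac35+\epsilon$.

\appendix
\section{Cumulants}\label{app}
We collect the standard facts used above; see for instance \cite{Sp}. The cumulants $c_j$ of a sequence $s_0=1,s_1,s_2,\ldots$ are defined by the formal identity
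\[\sum_{j\geq1}c_j\frac{z^j}{j!}=\log\sum_{j\geq0}s_j\frac{z^j}{j!}.\]
Thus $c_j$ is a polynomial in $s_1,\ldots,s_j$, homogeneous of weight $j$ when $s_i$ has weight $i$. Conversely, $s_k=\sum_\pi\prod_{B\in\pi}c_{\abs B}$, summed over all partitions $\pi$ of $[k]$. The cumulants of a bounded random variable are those of its sequence of moments. Adding a constant to the variable changes only the first, which gives \eqref{eq-part}.

The joint cumulant $\kappa(Z_1,\ldots,Z_s)$ of bounded random variables is the coefficient of $z_1\cdots z_s$ in $\log\E\prod_i(1+z_iZ_i)$. It is multilinear, and it is $O_s(1)$ if all $\abs{Z_i}\leq1$. Moreover $\kappa(Z,\ldots,Z)$, with $s$ arguments, is the $s$th cumulant of $Z$, so that formally $\log\E\exp Z=\sum_{s\geq1}\kappa(Z,\ldots,Z)/s!$.

Finally, suppose that some $\emptyset\neq T\subsetneq[s]$ satisfies
\[\E\prod_{i\in B}Z_i=\Bigl(\E\prod_{i\in B\cap T}Z_i\Bigr)\Bigl(\E\prod_{i\in B\setminus T}Z_i\Bigr)\quad\text{for all }B\subseteq[s].\]
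Then $\E\prod_i(1+z_iZ_i)$ is a product of two polynomials, in the variables indexed by $T$ and by its complement. Its logarithm has no term $z_1\cdots z_s$, and so $\kappa(Z_1,\ldots,Z_s)=0$.

\begin{thebibliography}{10}
\bibitem{BK} T. F. Bloom and V. Kuperberg, \emph{Odd moments and adding fractions}, arXiv:2312.09021.
\bibitem{dlB} R. de la Bret\`eche, \emph{R\'epartition conjointe de trois nombres premiers et applications}, arXiv:2410.02480.
\bibitem{EP} C. Elsholtz and S. Planitzer, \emph{The number of solutions of the Erd\H{o}s--Straus equation and sums of $k$ unit fractions}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{150} (2020), 1401--1427.
\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on Cayley's cubic surface}, Bonner Math. Schriften \textbf{360} (2003); arXiv:math/0210333.
\bibitem{KK1} S. V. Konyagin and M. A. Korolev, \emph{On a symmetric Diophantine equation with reciprocals}, Proc. Steklov Inst. Math. \textbf{294} (2016), 67--77.
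\bibitem{KK2} S. V. Konyagin and M. A. Korolev, \emph{Irreducible solutions of an equation involving reciprocals}, Sb. Math. \textbf{208} (2017), 1818--1834.
\bibitem{K} V. Kuperberg, \emph{Odd moments in the distribution of primes}, arXiv:2109.03767.
\bibitem{MS} H. L. Montgomery and K. Soundararajan, \emph{Primes in short intervals}, Comm. Math. Phys. \textbf{252} (2004), 589--617.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. (2) \textbf{123} (1986), 311--333.
\bibitem{Sp} T. P. Speed, \emph{Cumulants and partition lattices}, Austral. J. Statist. \textbf{25} (1983), 378--388.
\end{thebibliography}

\end{document}
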